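\documentclass[a4paper,11pt]{report}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{observation}[definition]{Observation}
\newtheorem{notation}[definition]{Notation}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\mm}{\mathfrak m}\newcommand{\nn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
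\newcommand{\cV}{\mathcal V}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hi}{Hilb}\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}
\title{Universality of the homology\\ of the two flag Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{R\'esum\'e}
Toute repr\'esentation galoisienne irr\'eductible intervenant dans la cohomologie d'une vari\'et\'e projective lisse sur $\QQ$ intervient aussi, \`a torsion de Tate pr\`es, dans celle du sch\'ema de Hilbert ponctuel $\Hi^{n,m}(0)$ du plan, d\`es que $n$ et $m-n$ sont assez grands. Ces sch\'emas n'admettent donc pas de pavage affine en g\'en\'eral.

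\medskip\noindent\textbf{Mots-cl\'es.} Sch\'ema de Hilbert, drapeaux d'id\'eaux, pavage affine, universalit\'e.

\chapter*{Abstract}
Let $\Hi^{n,m}(0)$ be the scheme of pairs of ideals $J\supset I$ of colengths $n$ and $m$, supported at the origin of the plane. We prove that every irreducible Galois representation found in the cohomology of a smooth projective variety over $\QQ$ is found, up to Tate twist, in the cohomology of $\Hi^{n,m}(0)$ as soon as $n$ and $m-n$ are large. The same holds for all longer flags that contain these two colengths. In particular these spaces have odd homology and no affine paving. The main step is to show that the point counts of varieties of nested pairs of quasi-homogeneous ideals span, over $\QQ(q)$ and for large odd $q$, the point counts of all schemes of finite type over $\ZZ$.

\medskip\noindent\textbf{Keywords.} Hilbert scheme, flags of ideals, affine paving, Galois representations, universality.

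\chapter*{Introduction}

The homology of the punctual Hilbert scheme $\Hi^n(0)$ of the plane is governed by Young diagrams. Ellingsrud and Str\o mme \cite{ES} paved this space by affine cells, one for each diagram, and their result is the local input for G\"ottsche's formula \cite{Go}. It is natural to ask for a similar description of the flag Hilbert scheme $\Hi^{\nn}(0)$, where $\nn=(n_1<\dots<n_s)$. This is the projective scheme of chains of ideals $I_1\supset\dots\supset I_s$ of colengths $n_1,\dots,n_s$, supported at the origin.

The known cases are encouraging. Cheah \cite{Ch} paved $\Hi^{n,n+1}(0)$. Boccalini \cite{Bo} paved $\Hi^{n,n+2}(0)$ and $\Hi^{n,n+1,n+2}(0)$ and summed their Poincar\'e polynomials. He also found that the attracting sets become singular for longer flags, and left open whether a paving exists there. Fasola, Graffeo, Lewa\'nski and Ricolfi \cite{FGLR} computed the motives of $\Hi^{2,m}(0)$ and $\Hi^{3,m}(0)$, which are polynomials in the Lefschetz class. On the other hand, punctual flag Hilbert schemes are usually reducible \cite{BE}, and the global ones can be reducible when there are enough steps \cite{RT,RS,GGGL}. Hilbert schemes of points are known to satisfy a form of Vakil's Murphy's law \cite{Va} in ambient spaces of large dimension \cite{Je}.

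We show that two ideals in two variables already produce the cohomology of all varieties over $\QQ$. By a \emph{constituent} we mean an irreducible subquotient.

\begin{theorem}\label{A}
Let $Y$ be a smooth projective variety over $\QQ$, and let $V$ be a constituent of the Galois representation $H^*(Y_{\overline\QQ},\QQ_\ell)$. There is an integer $N$ such that a Tate twist of $V$ is a constituent of
\[
H^*\big(\Hi^{n,m}(0)_{\overline\QQ},\QQ_\ell\big)\qquad\text{whenever } n\ge N \text{ and } m-n\ge N.
\]
The same holds for $\Hi^{\nn}(0)$ whenever two of the entries of $\nn$ satisfy these inequalities.
\end{theorem}

\begin{corollary}\label{B}
For every $j\ge1$ there is an $N$ such that, for all $\nn$ as in Theorem \ref{A}, the cohomology of the complex variety $\Hi^{\nn}(0)$ has a nonzero Hodge number $h^{a,b}$ with $a-b=j$. These varieties have nonzero odd homology. They have no affine paving, and no stratification by products of affine spaces and tori.
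\end{corollary}

The number of ideals cannot be lowered, by \cite{ES}. The corollary applies to $\Hi^{n,n+1,\dots,n+s}(0)$ for all $n$ and all $s\ge2N$, so it answers the question left open in \cite{Bo} for all sufficiently long flags.

Both statements come from a result on point counts. Give the two coordinates of the plane the degrees $3$ and $2$, and call \emph{weighted stratum} the scheme of nested pairs of homogeneous ideals with two given Hilbert functions. For a single ideal such schemes are smooth and irreducible \cite{MS}.

\begin{theorem}\label{C}
For every scheme $Y$ of finite type over $\ZZ$ there are finitely many weighted strata $G_i$ and rational functions $c_i\in\QQ(q)$ such that
\[
\#Y(\FF_q)=\sum_i c_i(q)\,\#G_i(\FF_q)
\]
for all sufficiently large odd prime powers $q$.
\end{theorem}

The form of this statement is borrowed from the theorem of Belkale and Brosnan on graph hypersurfaces \cite{BB}. As there, the argument ends by encoding polynomial equations in incidence conditions, in the manner of von Staudt and Mn\"ev \cite{Mn}. The difficulty in our case is that a pair of ideals offers a single inclusion, and arbitrarily many independent conditions have to be extracted from it.

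We do not estimate $N$. We also do not decide whether $\#\Hi^{n,m}(0)(\FF_q)$ is always a polynomial, because constituents may cancel in the alternating sum.

In Chapter 1 we define the weighted strata and recall how the cohomology of a fixed locus is seen in the ambient space. We also show that $\Hi^{40,80}(0)$ has odd homology.

In Chapter 2 we pass from pairs of ideals to submodules of direct sums of \emph{blocks}, which are cokernels of square matrices of binary forms.

In Chapter 3 we prove that arbitrary coincidences can be imposed among the zeros of the determinants of different blocks.

In Chapter 4 we study one family of $2\times2$ blocks and find that it detects involutions of the projective line. From the involutions we recover addition and multiplication, and we deduce the three statements above.

\chapter{Fundamental facts}

In this chapter we introduce the fixed loci that we will count. The spaces are singular, so we use equivariant localization in place of the Bia\l ynicki-Birula decomposition.

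\section{Weighted strata}

\begin{definition}
Let $R'=k[\xi,\eta]$ with $\deg\xi=3$ and $\deg\eta=2$. For finitely supported functions $h_1,h_2$, the \emph{weighted stratum} $G_{h_1,h_2}$ parametrizes the pairs $J\supset I$ of homogeneous ideals such that $R'/J$ and $R'/I$ have Hilbert functions $h_1$ and $h_2$.
\end{definition}

This is a closed subscheme of a product of Grassmannians over $\ZZ$. It is open and closed in the fixed locus of $\Hi^{n,m}(0)$ for the action of $\TT=\mathbb G_m$ with weights $(3,2)$, where $n=\sum h_1(d)$ and $m=\sum h_2(d)$. We allow $n=0$ and $n=m$.

\begin{definition}
A \emph{scalar} is an element of $\QQ(q)$. A function of $q$ is \emph{accessible} if, for all large odd prime powers $q$, it agrees with a finite linear combination, with scalar coefficients, of functions $\#G_{h_1,h_2}(\FF_q)$.
\end{definition}

All numerical data, such as ranks, degrees and Hilbert functions, are chosen independently of $q$. We always assume that $q$ is odd and large with respect to them. We write $[\,\cdot\,]$ for the indicator of a condition.

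\section{Torus action and cohomology}

The next lemma is standard. We use it for $\ell$-adic cohomology with its Galois action, and for rational cohomology with its mixed Hodge structure.

\begin{lemma}\label{loc}
Let $\TT$ act on a projective scheme $X$ over $\QQ$, and let $Z$ be open and closed in $X^{\TT}$.
\begin{itemize}
\item[(1)] Every constituent of $H^*(Z)$ is a Tate twist of a constituent of $H^*(X)$.
\item[(2)] If $H^{\rm odd}(X)=0$, then $H^{\rm odd}(Z)=0$. If in addition $X^{\TT}$ is finite, then $H^*(X(\CC))$ has only Hodge types $(a,a)$.
\end{itemize}
\end{lemma}

\begin{proof}
By the localization theorem \cite[Theorem 6.2]{GKM}, the restriction
\[
H^j_{\TT}(X)\to H^j_{\TT}(X^{\TT})=\bigoplus_{i\ge0}H^{j-2i}(X^{\TT})(-i)
\]
is bijective for $j\gg0$. We also have the Gysin sequence
\[
H^{j-1}(X)\to H^{j-2}_{\TT}(X)(-1)\to H^j_{\TT}(X)\to H^j(X)\to H^{j-1}_{\TT}(X)(-1).
\]
Both can be computed on the schemes $(X\times(\mathbb A^e\setminus0))/\TT$ with $e\gg0$, so they respect the Galois and Hodge structures. By induction on $j$, the constituents of $H^j_{\TT}(X)$ are twists of constituents of the groups $H^{j-2i}(X)$. This proves (1) and the first part of (2). If $H^{\rm odd}(X)=0$, the sequence shows that $H^*_{\TT}(X)$ surjects onto $H^*(X)$ and is torsion free over $H^*_{\TT}(\mathrm{pt})$. It therefore embeds in $H^*_{\TT}(X^{\TT})$, and the last claim follows.
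\end{proof}

\begin{example}
In this example only, give both coordinates degree one. Consider the pairs $J\supset I$ with Hilbert functions
\[
(1,2,3,4,5,5,4,4,3,3,2,2,1,1),\qquad(1,2,3,4,\underbrace{5,\dots,5}_{10},4,4,3,3,2,2,1,1).
\]
If an ideal has codimension $j\le d$ in degrees $d$ and $d+1$, then in these degrees it consists of the multiples of one form of degree $j$; see Observation \ref{persist}(2). So each of the two ideals amounts to a chain of forms $g_1\mid g_2\mid\dots\mid g_5$ with $\deg g_j=j$, and $J\supset I$ means that the two quintics agree.

Thus we are counting pairs of ordered quintuples in $\PP^1(\FF_q)$ that differ by a permutation. With $(z)_j=z(z-1)\cdots(z-j+1)$ and $z=q+1$, their number is
\[
120(z)_5+600(z)_4+650(z)_3+125(z)_2+z=120q^5+50q^3+125q^2-44q+1.
\]
By the trace formula, the negative coefficient forces odd cohomology. By Lemma \ref{loc}(2), the space $\Hi^{40,80}(0)$ has odd homology, and hence no affine paving.
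\end{example}

\chapter{From pairs of ideals to blocks}

The goal of this chapter is Proposition \ref{blocks}, which allows us to count submodules of modules that are far from being ideals. We first use the weights $(3,2)$ to prescribe a presentation of the larger ideal. We then apply M\"obius inversion to the condition that its presentation matrix has full rank everywhere.

\section{Prescribing a presentation}

\begin{notation}
From now on $k=\FF_q$, the ring $R=k[x,y]$ has its standard grading, and $\mm=(x,y)$. Modules and submodules are graded, free modules have finite rank, and maps have degree zero. We write $\wt M$ for the sheaf on $\PP^1$ associated with $M$.

A module $Q$ has \emph{invariants} $(h,\beta)$ if $Q$ and $Q/\mm Q$ have Hilbert functions $h$ and $\beta$. For finitely supported $h$, we denote by $\Quot^h(M)$ the \emph{number} of submodules $K\subset M$ such that $M/K$ has Hilbert function $h$. We denote by $\Quot^{h,\beta}(M)$ the number of those for which $M/K$ has invariants $(h,\beta)$.
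\end{notation}

If $Q$ has invariants $(h,\beta)$, Nakayama's lemma gives
\begin{equation}\label{surj}
\Big|\Surj\Big(\bigoplus_dR(-d)^{n_d},Q\Big)\Big|=\prod_d\Big(q^{n_dh(d)}\prod_{0\le i<\beta(d)}(1-q^{i-n_d})\Big).
\end{equation}

The next proof reads a quasi-homogeneous ideal as a system of nested homogeneous ideals. For the weights $(1,e)$ this device appears in Buryak \cite{Bu}.

\begin{lemma}\label{betti}
Let $J$ range over the ideals of finite colength in $R$ with given invariants. Then $\sum_J\Quot^{h,\beta}(J)$ is accessible.
\end{lemma}

\begin{proof}
Put $x=\xi^2$ and $y=\eta^3$, so that $R'=\bigoplus\xi^i\eta^jR$ with $0\le i\le1$ and $0\le j\le2$. The six numbers $3i+2j$ are distinct modulo $6$. Hence a homogeneous ideal of $R'$ is the same as six ideals $J^{ij}\subset R$, increasing in $i$ and in $j$, with $xJ^{1j}\subset J^{0j}$ and $yJ^{i2}\subset J^{i0}$.

Consider a weighted stratum in which the six components of the smaller ideal have the same Hilbert function, and so do the components $J^{10},J^{01},J^{11},J^{02}$ of the larger one. The former are then a single ideal $I$, and the latter a single ideal $J$. The remaining conditions are
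\[
\mm J+I\subset J^{00}\subset J\subset J^{12}\subset(J:\mm).
\]
Let $\beta$ be the Hilbert function of $J/(\mm J+I)$, and let $s$ be that of the socle of $R/J$. The number of points of the stratum is
\[
\sum_{J\supset I}\ \prod_d\binom{\beta(d)}{a_d}_q\binom{s(d)}{b_d}_q ,
\]
where the Hilbert functions of $I$ and $J$ and the integers $a_d,b_d$ can be chosen freely. The matrix of Gaussian binomials is unitriangular. So the number of pairs with prescribed Hilbert functions, $\beta$ and $s$ is accessible. Finally $\mathrm{Tor}_1(J,k)=\mathrm{soc}(R/J)(-2)$, so $s$ and the Hilbert function of $J$ determine the invariants of $J$.
\end{proof}

Call a map of free modules \emph{unimodular} if it is injective on the fibre at every point of $\PP^1$.

\begin{lemma}\label{unimod}
Let $F,F_0$ be free with $\rk F_0>\rk F$. Then
\[
\Theta(F,F_0)=\sum_{\varphi\colon F\to F_0\ \mathrm{unimodular}}\Quot^{h,\beta}(\coker\varphi)
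\]
is accessible.
\end{lemma}

\begin{proof}
We use induction on $r=\rk F_0-\rk F$. Let $r=1$. Then $\coker\varphi$ has positive depth and is locally free of rank one away from $\mm$. It is therefore isomorphic to $J(t)$ for a unique ideal $J$ of finite colength. The shift $t$ and the Hilbert function of $J$ are determined by $F$ and $F_0$.

Conversely, for $J$ with this Hilbert function, the kernel of any surjection $F_0\to J(t)$ is free and has the Hilbert function of $F$. So $J$ arises from exactly $|\Surj(F_0,J(t))|\,|\Aut F|/(q-1)$ maps $\varphi$. By \eqref{surj} this is a scalar depending only on the invariants of $J$, and Lemma \ref{betti} applies.

Let $r\ge2$. We add to $\varphi$ a column of degree $d\gg0$, which does not change $\Quot^{h,\beta}$. The sheaf $\cE$ associated with $\coker\varphi$ is a bundle of rank $r$ and fixed degree. Put $\chi=\chi(\cE(d))$. The inverse of the zeta function of $\PP^1$ is $1-(q+1)X+qX^2$. Hence the number of nowhere vanishing sections of $\cE(d)$ is
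\[
(q^\chi-1)-(q+1)(q^{\chi-r}-1)+q(q^{\chi-2r}-1)=q^\chi(1-q^{-r})(1-q^{1-r}).
\]
It follows that $\Theta(F\oplus R(-d),F_0)$ is a nonzero scalar multiple of $\Theta(F,F_0)$.
\end{proof}

\section{M\"obius inversion}

\begin{definition}
For a closed point $P\in\PP^1$ put $q_P=q^{\deg P}$. For a torsion sheaf $\cT$, let $c_P(\cT)$ be the number of cyclic summands of its stalk at $P$. Call $\cT$ \emph{semisimple} if it is a sum of residue fields $k(P)$. We set
\[
\mu(\cT)=\prod_P(-1)^{c_P}q_P^{\binom{c_P}2}\ \text{ if $\cT$ is semisimple},\qquad\mu(\cT)=0\ \text{ otherwise}.
\]
A \emph{shape} is a pair $(F,E)$ of free modules of the same rank. A \emph{block} of this shape is the cokernel $T_\varphi$ of an injective map $\varphi\colon F\to E$. We put $\mu(\varphi)=\mu(\wt T_\varphi)$. Sums attached to a shape run over all injective $\varphi$.
\end{definition}

\begin{lemma}\label{hom}
For every shape $(F,E)$ and all $(h,\beta)$, the function
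\[
H(F,E)=\sum_\varphi\mu(\varphi)\sum_Q\frac{|\Hom(T_\varphi,Q)|}{|\Aut Q|}
\]
is accessible. Here $Q$ runs over the isomorphism classes of finite length modules with invariants $(h,\beta)$.
\end{lemma}

\begin{proof}
Fix an interval $D$ that contains the support of $h$ and the degrees of the generators of $F$ and $E$. Let $F_0=\bigoplus_{d\in D}R(-d)^{n_d}$ with all $n_d$ large.

Take any $\psi\colon F\to F_0$. Let $\kappa_P$ be the dimension of its kernel on the fibre at $P$, and let $\kappa$ be the generic value of $\kappa_P$. The bundles $\cE\supset\wt F$ with semisimple quotient correspond to the finitely supported families of subspaces of the fibres of $\wt F$. The map $\psi$ extends to $\cE$ exactly when it kills these subspaces. By the $q$-binomial theorem,
\[
\sum_{\cE}\mu(\cE/\wt F)\,X^{\len(\cE/\wt F)}\,[\psi\text{ extends to }\cE]=\prod_P\prod_{0\le i<\kappa_P}\big(1-(q^iX)^{\deg P}\big).
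\]
For each $i<\kappa$ the product over all $P$ equals $(1-q^iX)(1-q^{i+1}X)$. So the right side is a polynomial of degree $2\kappa+\sum_P(\kappa_P-\kappa)\deg P$. Looking at a nonzero minor of $\psi$ of maximal size, we bound this degree by a number $L$ that depends only on $F$ and $D$. The value at $X=1$ is $[\psi\text{ is unimodular}]$.

We insert this into $\Theta(F,F_0)$, keeping only the terms with $\len(\cE/\wt F)\le L$. Write $\cE=\wt{E'}$ with $E'\supset F$ free. Finitely many isomorphism classes of $E'$ occur. We take $L$ large enough to include the colength of $\wt F$ in $\wt E$.

Let $K\subset F_0$ have quotient $Q$. Since $E'$ is free, the number of maps $E'\to F_0$ that send $F$ into $K$ is
\[
|\Hom(E'/F,Q)|\cdot|\Hom(E',F_0)|\,/\,|\Hom(E',Q)|.
\]
Each $Q$ comes from $|\Surj(F_0,Q)|/|\Aut Q|$ submodules $K$. Therefore
\[
\Theta(F,F_0)=|\Surj(F_0,Q)|\sum_{E'}q^{\sum_dn_da_d(E')}\,\frac{H(F,E')}{|\Aut E'|\,|\Hom(E',Q)|},
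\]
where $a_d(E')=\dim\Hom(E',R(-d))$. The two factors that mention $Q$ are nonzero scalars depending only on its invariants.

Now vary the $n_d$. By Vandermonde's determinant, the part of the sum with a given vector $(a_d)_{d\in D}$ is accessible. If $E'=\bigoplus R(-e_i)$, then $e_i\le\max D$ and $a_d(E')=\sum_i\max(e_i-d+1,0)$. So the vector determines how many $e_i$ are equal to each $d\in D$. Since $\rk E'=\rk E$, the vector of $E$ belongs to $E$ alone.
\end{proof}

\begin{lemma}\label{quot}
For every shape, every $r\ge0$ and every $h$, the function $\sum_\varphi\mu(\varphi)\Quot^h(R^r\oplus T_\varphi)$ is accessible.
\end{lemma}

\begin{proof}
We have $\Quot^h(M)=\sum_Q|\Surj(M,Q)|/|\Aut Q|$. Apply M\"obius inversion on the submodules $Q'$ with $\mm Q\subset Q'\subset Q$, and count the pairs $Q'\subset Q$ as extensions. We obtain
\[
\Quot^h(M)=\sum_{C,Q'}\Big(\prod_d(-1)^{s_d}q^{\binom{s_d}2}\Big)\frac{|\Ext^1(C,Q')|}{|\Hom(C,Q')|\,|\Aut C|}\cdot\frac{|\Hom(M,Q')|}{|\Aut Q'|},
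\]
where $C=\bigoplus k(-d)^{s_d}$ and the Hilbert functions of $C$ and $Q'$ add up to $h$.

Let $Q'$ have invariants $(h',\beta')$. The groups $\Ext^i(k(-d),Q')$ are the cohomology of the Koszul complex $Q'_d\to(Q'_{d+1})^2\to Q'_{d+2}$. Hence
\[
\dim\Ext^1(k(-d),Q')-\dim\Hom(k(-d),Q')=\beta'(d+2)-h'(d)+2h'(d+1)-h'(d+2).
\]
So the coefficient of $|\Hom(M,Q')|/|\Aut Q'|$ is a scalar depending only on $C$ and $(h',\beta')$. The same is true of $|\Hom(R^r,Q')|$, and we conclude by Lemma \ref{hom}.
\end{proof}

\begin{proposition}\label{blocks}
Let $(F_i,E_i)$, $1\le i\le s$, be shapes such that all generator degrees of each shape are smaller than all those of the next. For all $r$ and $h$, the following function is accessible:
\[
\sum_{\varphi_1,\dots,\varphi_s}\mu(\varphi_1)\cdots\mu(\varphi_s)\,\Quot^h(R^r\oplus T_{\varphi_1}\oplus\dots\oplus T_{\varphi_s}).
\]
\end{proposition}

\begin{proof}
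We apply Lemma \ref{quot} to the sum of the shapes. It is enough to show how a sum of two shapes splits, for then we can repeat the argument. By degrees, $\varphi$ is triangular, with diagonal entries $\varphi_1,\varphi_2$ and a corner entry $\psi\colon F_2\to E_1$. Write $T_i=T_{\varphi_i}$.

The class of the extension $T_\varphi$ defines a linear surjection $\Hom(F_2,E_1)\to\Ext^1(T_2,T_1)$. In the degrees of the generators of $F_2$ and $E_2$ we have $(T_1)_d=H^0(\wt T_1(d))$. Computing with the resolution $F_2\to E_2$, we get $\Ext^1(T_2,T_1)=\Ext^1(\wt T_2,\wt T_1)$.

So $\wt T_\varphi$ is semisimple if and only if both $\wt T_i$ are semisimple and the class vanishes. In that case $T_\varphi\cong T_1\oplus T_2$. The class vanishes for $|\Hom(F_2,E_1)|/\epsilon$ choices of $\psi$, where $\epsilon=\prod_Pq_P^{c_P(\wt T_1)c_P(\wt T_2)}$. On the other hand $\mu(\varphi)=\epsilon\,\mu(\varphi_1)\mu(\varphi_2)$. The factors $\epsilon$ cancel.
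\end{proof}

\chapter{Coupling the blocks}

In this chapter we force different blocks to be supported at the same points of $\PP^1$. We build a quotient of $R^r\oplus\bigoplus T_{\varphi_i}$ in order of increasing degree. Between two blocks it is described by a torsion sheaf, so each block acts as an operator on torsion sheaves. This point of view comes from the Hall algebra of $\PP^1$; see Kapranov \cite{Kap}.

The idea is to send a sum of sheaves $\cO/P^2$ through all the blocks. Such a sheaf either crosses a block unchanged, picking up a weight that records the common support, or it acquires a summand $k(P)$. We arrange that such a summand can never be removed, so that these terms contribute nothing.

\section{Operators on torsion sheaves}

For a torsion sheaf $\cT$ put $\Gamma(\cT)=\bigoplus_{d\in\ZZ}H^0(\cT(d))$. We need two elementary cases of Gotzmann persistence.

\begin{observation}\label{persist}
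(1) Let $\len\cT\le q$, and let $K\subset\Gamma(\cT)$ be a submodule with $\dim K_d=\dim K_{d+1}$. Then $K$ agrees in these two degrees with $\Gamma(\cK)$ for a unique subsheaf $\cK$. Indeed, some linear form $l$ is invertible on $\cT$. We have $lK_d=K_{d+1}$, so $K_d$ is stable under $x/l$ and $y/l$.

(2) Let $d\ge L$, and let $K\subset R^r$ have codimension $L$ in degrees $d$ and $d+1$. Then $K$ agrees in these degrees with the sections of a unique subsheaf $\cK\subset\cO^r$ of colength $L$. To see this, let $\cK$ be generated by $K_d$ and put $V_j=R_jK_d$. The numbers $\dim V_{j+1}-\dim V_j=\dim V_{j+1}/yV_j$ do not increase, because $x$ maps each of these quotients onto the next. The first is at most $r$. Their limit is $\rk\cK$, which is $r$ because $\dim K_d>(r-1)(d+1)$. So every $V_j$ has codimension $L$, and $\cK$ has colength $L$. Finally, every subsheaf of colength $L$ has $H^1(\cK(d'))=0$ for $d'\ge L$, so its sections have codimension $L$ in these degrees.
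\end{observation}

\begin{definition}
Let $\cH_L$ be the $\QQ$-vector space with basis the isomorphism classes $\langle\cT\rangle$ of torsion sheaves of length $L$, where length means $\dim_kH^0$. Thus $\cH_0=\QQ$. Put
\[
v_{r,L}=\sum_{\cK\subset\cO^r\text{ of colength }L}\langle\cO^r/\cK\rangle\in\cH_L .
\]
Take a shape, possibly zero, with generator degrees in an interval $[a,b]$. Take also a function $h$ on $\ZZ_{\ge a}$ with $h(d)=L'$ for $d\ge b$. They define a \emph{basic operator}
\[
\cH_L\to\cH_{L'},\qquad\langle\cT\rangle\mapsto\sum_\varphi\mu(\varphi)\sum_K\big\langle(\cT\oplus\wt T_\varphi)/\wt K\big\rangle .
\]
Here $K$ runs over the submodules of $\Gamma(\cT)_{\ge a}\oplus T_\varphi$ whose quotient has Hilbert function $h$. An operator is \emph{available} if it is a linear combination, with scalar coefficients, of composites of basic operators.
\end{definition}

\begin{lemma}\label{transfer}
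If $\mathbf X\colon\cH_L\to\cH_0$ is available, then $\mathbf Xv_{r,L}$ is accessible.
\end{lemma}

\begin{proof}
We may assume that $\mathbf X$ is a composite of $s$ basic operators. Shifting all the degrees of a basic operator does not change it. So we may assume that the intervals satisfy $a_1=L+2$ and $a_{i+1}=b_i+2$.

Let $h$ be the Hilbert function of $R^r$ in degrees below $L$, and let $h(L)=h(L+1)=L$. On $[a_i,b_i+1]$ let $h$ be the function of the $i$-th operator, and let it be zero afterwards. We evaluate the sum of Proposition \ref{blocks} by choosing the submodule in order of increasing degree.

By Observation \ref{persist}(2), the choices in degrees below $a_1$ are the terms of $v_{r,L}$. Suppose that the choices have been made in degrees below $a_i$, and divide by the submodule that they generate. By induction, the result in degrees $\ge a_i$ is the sum of $\Gamma(\cT)$ and the blocks with index $\ge i$, where $\cT$ is the sheaf reached so far. In degrees $\ge b_i$ we have $\Gamma(\cT)\oplus T_{\varphi_i}=\Gamma(\cT\oplus\wt T_{\varphi_i})$. Observation \ref{persist}(1) now shows that the choices in degrees $a_i,\dots,b_i+1$ are the terms of the $i$-th operator, and that the induction continues. Hence the sum equals $\mathbf Xv_{r,L}$.
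\end{proof}

\begin{example}
The zero shape with $h=L-n$ gives the operator
\[
\mathbf D_n\langle\cT\rangle=\sum_{\cK\subset\cT,\ \len\cK=n}\langle\cT/\cK\rangle .
\]
The shape $(R(-1)^n,R^n)$ with $a=0$ and $h=L+n$ forces $K=0$. Every sheaf $\cS$ of length $n$ comes from $|\GL_n(k)|^2/|\Aut\cS|$ maps of this shape. So the following operator is available too:
\[
\mathbf S_n\langle\cT\rangle=\sum_{\len\cS=n}\omega(\cS)\,\langle\cT\oplus\cS\rangle,\qquad\omega(\cS)=\frac{\mu(\cS)}{|\Aut\cS|}.
\]
\end{example}

The \emph{type} of $\cT$ is the multiset of the pairs $(\deg P,c_P(\cT))$ with $P$ in the support of $\cT$.

\begin{lemma}\label{proj}
The projector of $\cH_L$ onto the span of the sheaves of a given type is available.
\end{lemma}

\begin{proof}
Put $\mathbf D(u)=\sum\mathbf D_nu^n$ and $\mathbf S(v)=\sum\mathbf S_nv^n$. For semisimple $\cS$ we have
\[
\omega(\cS)=\prod_P\prod_{i=1}^{c_P(\cS)}(1-q_P^i)^{-1}.
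\]
Hence $\omega(\cS)$ times the number of subsheaves of $\cS$ isomorphic to $\cS_0$ equals $\omega(\cS_0)\omega(\cS/\cS_0)$.

A subsheaf of $\cT\oplus\cS$ is given by $\cK\subset\cT$, by $\cS_0\subset\cS$ and by a map $\cS_0\to\cT/\cK$. Since $\cS_0$ is a summand of $\cS$, the quotient is isomorphic to $\cT/\cK\oplus\cS/\cS_0$. This proves
\[
\mathbf D(u)\,\mathbf S(v)=\mathbf S(v)\,\mathbf M(uv)\,\mathbf D(u),
\]
where $\mathbf M(t)$ multiplies $\langle\cT\rangle$ by $\sum_{\cS_0}\omega(\cS_0)|\Hom(\cS_0,\cT)|\,t^{\len\cS_0}$. The series $\mathbf D$ and $\mathbf S$ have constant term $1$, so the coefficients of $\mathbf M$ are available.

The series $e_q(z)=\sum_cz^c/\prod_{i=1}^c(1-q^i)$ satisfies $e_q(qz)=(1-z)e_q(z)$. So the eigenvalue of $\mathbf M(t)$ on $\langle\cT\rangle$ is
\[
\prod_Pe_{q_P}\big(q_P^{c_P(\cT)}t^{\deg P}\big)=\Big(\prod_Pe_{q_P}(t^{\deg P})\Big)\prod_P\prod_{0\le i<c_P(\cT)}\big(1-(q^it)^{\deg P}\big).
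\]
The first factor is an invertible series with scalar coefficients. The second depends only on the type of $\cT$. It also determines the type, because the polynomials $1-(q^it)^n$ are multiplicatively independent. There are finitely many types in length $L$, so the projectors are polynomials in the coefficients of $\mathbf M$.
\end{proof}

\section{Sheaves without simple summands}

Let $\cV\subset\bigoplus_L\cH_L$ be the span of the sheaves that have some $k(P)$ as a direct summand. The projectors of Lemma \ref{proj} preserve $\cV$, and $\cV\cap\cH_0=0$. We write $\cO/P^i$ for the cyclic sheaf of order $i$ at $P$.

\begin{lemma}\label{remove}
For every $n\ge1$ there is an available operator $\mathbf W_n$ that preserves $\cV$ and sends $\cT=\bigoplus_P(\cO/P^2)^{c_P}$ to
\[
\sum_{\deg P=n,\ c_P>0}q_P^{c_P-1}\,\frac{q_P^{c_P}-1}{q_P-1}\ \big\langle\cT\text{ with one summand }\cO/P^2\text{ removed}\big\rangle .
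\]
\end{lemma}

\begin{proof}
Fix $P$ and put $z=q_P$. Suppose that a sheaf has $m_i$ summands $\cO/P^i$, and put $r_i=\sum_{j\ge i}m_j$. Dividing by a subsheaf isomorphic to $k(P)$ turns one summand $\cO/P^i$ into $\cO/P^{i-1}$. For a given $i$, these subsheaves are the lines of the socle that are divisible by $P^{i-1}$ and not by $P^i$. There are $z^{r_{i+1}}(z^{m_i}-1)/(z-1)$ of them. Let $\mathbf B_{P,i}$ be the operator that sums over these quotients.

Put $\mathbf A_n=\sum_{\deg P=n}\mathbf B_{P,1}$. This is the part of $\mathbf D_n$ that lowers $\sum_{\deg P=n}c_P$, so it is available by Lemma \ref{proj}. We define
\[
\mathbf W_n=\mathbf A_n\mathbf D_n-\mathbf D_n\mathbf A_n .
\]
The operator $\mathbf D_n$ is the sum of the $\mathbf B_{P,i}$ with $\deg P=n$ and of terms that act only at points of smaller degree. Operators at different points commute. By the formula above, $\mathbf B_{P,1}$ commutes with $\mathbf B_{P,i}$ for $i\ne2$. Hence $\mathbf W_n$ is the sum of the operators $\mathbf B_{P,1}\mathbf B_{P,2}-\mathbf B_{P,2}\mathbf B_{P,1}$ with $\deg P=n$. Each of them removes one summand $\cO/P^2$ and changes nothing else. Its coefficient is
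\[
z^{r_3}\frac{z^{m_2}-1}{z-1}\Big(z^{r_2-1}\frac{z^{m_1+1}-1}{z-1}-z^{r_2}\frac{z^{m_1}-1}{z-1}\Big)=z^{r_2+r_3-1}\,\frac{z^{m_2}-1}{z-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{cross}
For every shape and every finitely supported $h$, there is an available operator $\mathbf K\colon\cH_L\to\cH_L$ such that, for all $\cT$,
\[
\mathbf K\langle\cT\rangle\equiv\Big(\sum_\varphi\mu(\varphi)\Quot^h(T_\varphi)\prod_Pq_P^{\,c_P(\wt T_\varphi)\,c_P(\cT)}\Big)\langle\cT\rangle\pmod{\cV}.
\]
In particular $\mathbf K$ preserves $\cV$.
\end{lemma}

\begin{proof}
Take the basic operator of this shape with the function $L+h$, on an interval that contains the support of $h$ in its interior. Let $\wt T_\varphi$ be semisimple, let $K$ be one of the submodules in the definition, and let $K'$ be its projection to $T_\varphi$.

If $\wt{K'}\ne\wt T_\varphi$, then a complement of $\wt{K'}$ in $\wt T_\varphi$ is a nonzero semisimple summand of $(\cT\oplus\wt T_\varphi)/\wt K$. This term lies in $\cV$.

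If $\wt{K'}=\wt T_\varphi$, then $\wt K\cap\cT=0$, because $\len\wt K=\len\wt T_\varphi$. The module $\Gamma(\cT)$ has no nonzero submodule of finite length, so $K$ is the graph of a map $K'\to\Gamma(\cT)$. The quotient sheaf is then $\cT$, and $T_\varphi/K'$ has Hilbert function $h$. Conversely every such graph occurs. For each $K'$, the number of graphs is $|\Hom(K',\Gamma(\cT))|=|\Hom(\wt T_\varphi,\cT)|$, which is the product in the statement.
\end{proof}

\begin{definition}
We consider functions of $q$ and of finitely many variables, each ranging over the closed points of $\PP^1$ of a fixed degree. A shape, a function $h$ and integers $k_j\ge0$ define a \emph{block function}
\[
B(P_1,\dots,P_t)=\sum_{\varphi\,:\ \wt T_\varphi\,\cong\,\bigoplus_jk(P_j)^{k_j}}\Quot^h(T_\varphi).
\]
A function is \emph{admissible} if it is obtained from scalars, block functions and indicators $[P=P']$ by sums, products and summation over variables.
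\end{definition}

\begin{proposition}\label{couple}
An admissible function without free variables is accessible.
\end{proposition}

\begin{proof}
Expand the function and split the sums according to which variables coincide. We are left with sums
\begin{equation}\label{closed}
\sum_{P_1,\dots,P_t\ \text{distinct}}\ \prod_{i=1}^sB_i(P_1,\dots,P_t),\qquad\deg P_j=n_j,
\end{equation}
where $B_i$ is a block function with Hilbert function $h_i$ and multiplicities $k_{ij}$. If $s=0$ this is a scalar. We may also assume that $\sum_jn_jk_{ij}$ is the length of the sheaves of the $i$-th shape, since otherwise $B_i=0$.

Choose positive integers $c_{ij}$ with $c_{1j}\ge\dots\ge c_{sj}$ and $c_{sj}>c_{1,j-1}$. Put $L=2\sum_jn_jc_{1j}$ and $r=c_{1t}$. Project $v_{r,L}$ onto the type $\{(n_j,c_{1j})\}_j$. A sheaf of this type and length without simple summands has the form $\bigoplus_j(\cO/P_j^2)^{c_{1j}}$. The multiplicities are distinct, so they label the points. Modulo $\cV$ we therefore get a nonzero scalar times the sum of these sheaves over all tuples of distinct points.

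Now apply the operators $\mathbf K_1,\dots,\mathbf K_s$ given by Lemma \ref{cross} for the $s$ block functions. Between $\mathbf K_i$ and $\mathbf K_{i+1}$, lower the multiplicities from $c_{ij}$ to $c_{i+1,j}$, one unit at a time. Each step consists of an operator $\mathbf W_{n_j}$ followed by the projector onto the new type. After $\mathbf K_s$, remove in the same way all of $P_1$, then all of $P_2$, and so on. The nonzero multiplicities stay distinct throughout. So each projector selects the intended point, and each step contributes a nonzero scalar.

All these operators preserve $\cV$, and we end in $\cH_0$. By Lemma \ref{transfer}, the function
\[
\sum_{P_1,\dots,P_t\ \text{distinct}}\ \sum_{\varphi_1,\dots,\varphi_s}\ \prod_i\Big(\mu(\varphi_i)\Quot^{h_i}(T_{\varphi_i})\prod_jq^{\,n_j\,c_{ij}\,c_{P_j}(\wt T_{\varphi_i})}\Big)
\]
is accessible. The permitted matrices $(c_{ij})$ fill arbitrarily large boxes. By Vandermonde's determinant, the part of the sum with $c_{P_j}(\wt T_{\varphi_i})=k_{ij}$ for all $i,j$ is accessible. In this part, comparing lengths gives $\wt T_{\varphi_i}\cong\bigoplus_jk(P_j)^{k_{ij}}$, so each $\mu(\varphi_i)$ is a fixed nonzero scalar. This part is therefore a nonzero scalar multiple of \eqref{closed}.
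\end{proof}

\chapter{Binary quartics and universality}

It remains to find a block function that depends on the position of its points in a way that we can compute. We will use $2\times2$ matrices of quadrics with irreducible determinant, multiplied by a common form. From them we extract, in this order, certain involutions of $\PP^1$, the group $\PSL_2(k)$, and the field operations of $k$.

When we sum over nonzero forms, we take them up to constants. We identify irreducible forms with closed points.

\section{A block attached to a quartic}

\begin{notation}
The letter $f$ denotes an irreducible quartic. Call $\Lambda\in\PP(R_4^*)$ \emph{nondegenerate} if the bilinear form $\Lambda(ab)$ on $R_2$ is nondegenerate. For a quartic $g$ we set
\[
\nu(g,f)=\#\{\Lambda\text{ nondegenerate}:\Lambda(g)=\Lambda(f)=0\}.
\]
\end{notation}

We recall Macaulay's correspondence, together with the fact that Gorenstein quotients of $R$ of finite length are complete intersections \cite[Chapter 21]{Ei}. They give a bijection between nondegenerate $\Lambda$ and planes $U\subset R_3$ spanned by two coprime cubics. Here $R_1U=\ker\Lambda$ and $U=\{u:\Lambda(uR_1)=0\}$.

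\begin{observation}\label{indep}
For a cubic $u$, the number of nondegenerate $\Lambda$ with $u\in U$ and $\Lambda(f)\neq0$ does not depend on $f$. Indeed, these $\Lambda$ are functionals on $(R/u)_4$, and $(R/u)_d=H^0((\cO/u)(d))$ for $d\ge2$. Two irreducible quartics differ by a unit of $\cO/u$, and composing $\Lambda$ with a unit preserves nondegeneracy. Summing over $u$, we see that the number of nondegenerate $\Lambda$ with $\Lambda(f)\ne0$ does not depend on $f$ either.
\end{observation}

\begin{definition}
Let $p$ be a squarefree form of degree $e-2\ge2$ with no irreducible factor of degree four. Let $h=(2,3,4,\dots,4,2,1)$, where the entries are in degrees $0,\dots,e+1$. We put
\[
B(p,f)=\sum_\psi\Quot^h\big(\coker(p\psi\colon R(-e)^2\to R^2)\big),
\]
where $\psi$ runs over the $2\times2$ matrices of quadrics with $\det\psi\in k^*f$.
\end{definition}

The matrices $p\psi$ are exactly the maps of this shape with cokernel sheaf $(\cO/p)^2\oplus\cO/f$. So $B$ is a block function of $f$ and of the irreducible factors of $p$.

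\begin{lemma}\label{gadget}
Put $\gamma=|\PGL_2(k)|\,|\GL_2(k)|$. There is a number $C(p)$, independent of $f$, such that
\[
B(p,f)=C(p)-\gamma\sum_{\deg g=4,\ \gcd(g,p)=1}\nu(g,f).
\]
\end{lemma}

\begin{proof}
Write $T=\coker(p\psi)$. A submodule counted by $\Quot^h(T)$ has in degree one a line $kz\subset R_1^2$. So $\Quot^h(T)=\sum_{kz}\Quot^h(T/Rz)$. The set of matrices $\psi$ is invariant under the action of $\GL_2(k)$ on $R^2$, and we use this action to normalize $z$.

\smallskip\emph{Step 1: the entries of $z$ are proportional.} We may take $z=(0,l)$. Then $T/Rz$ is the quotient of $R\oplus R/l$ by the columns of $p\psi$. Modulo $l$ the two rows of $\psi$ are independent, since $l\nmid f$. The automorphisms of $R\oplus R/l$ allow us to rescale the second row and to add multiples of the first row to it. So $T/Rz$ depends only on $p$, $l$ and the first row $(a,b)$ of $\psi$.

The quadrics $a,b$ are coprime. Each coprime pair occurs for exactly $q(q-1)$ matrices $\psi$, because the map $R_2^2\to R_4$, $(c,d)\mapsto ad-bc$, is onto with kernel of dimension one. Hence the contribution of these $z$ does not depend on $f$.

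\smallskip\emph{Step 2: the entries of $z$ are independent.} There are $|\PGL_2(k)|$ such lines, and we may take $z=(y,-x)$. Then $R^2/Rz\cong\mm(1)$, and the columns of $\psi$ become the cubics $(u_1,u_2)=(x,y)\psi$. They are coprime, because $xf$ and $yf$ lie in the ideal that they generate.

Conversely, fix coprime cubics $u_1,u_2$, with span $U$ and functional $\Lambda$. The matrices of quadrics with $(x,y)\psi=(u_1,u_2)$ are obtained from one of them by adding $l_1z$ and $l_2z$ to its columns, with $l_1,l_2\in R_1$. This adds $l_1u_2-l_2u_1$ to the determinant. So the determinant runs exactly once through a coset of $R_1U=\ker\Lambda$.

This coset does not contain zero. Otherwise some $\psi$ would be the product of a column and a row, and $u_1,u_2$ would have a common factor. So exactly one of these matrices has $\det\psi\in k^*f$ if $\Lambda(f)\neq0$, and none does otherwise. The contribution of Step 2 is thus
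\begin{equation}\label{steptwo}
\gamma\sum_{\Lambda\ \text{nondegenerate},\ \Lambda(f)\neq0}\#\{\mathfrak a\supset pU\}.
\end{equation}
Here $\mathfrak a$ runs over the ideals for which $R/\mathfrak a$ has Hilbert function $(1,2,3,4,\dots,4,2,1)$, in degrees $0,\dots,e+2$.

\smallskip\emph{Step 3: counting the ideals $\mathfrak a$.} Up to degree $e\ge4$, the ideal $\mathfrak a$ is generated by one quartic $g$. Put $A=R/g$, and let $W\subset A_{e+1}$ be the image of $pU$. The remaining data are a plane $V$ with $W\subset V\subset A_{e+1}$ and a hyperplane $H$ with $R_1V\subset H\subset A_{e+2}$. Let $n_g(\Lambda)$ be the number of such pairs.

Suppose that $g$ is coprime to $p$. Then $\dim W=2$, so $V=W$. The space $R_1W$ is isomorphic to the image of $\ker\Lambda$ in $A_4$. It is a hyperplane if $\Lambda(g)=0$, and it is everything otherwise. Hence $n_g(\Lambda)=[\Lambda(g)=0]$.

Suppose now that $g_0=g/\gcd(g,p)$ has degree at most three. We first choose $H\supset R_1W$. The space $(H:\mm)_{e+1}$ is a plane, which must be $V$, unless $H=lA_{e+1}$ for a linear factor $l$ of $g$. In that case it has dimension three, and $H\supset R_1W$ if and only if $l\mid p$. So, for fixed $p$ and $g$, the number $n_g(\Lambda)$ depends only on $\dim W$ and $\dim R_1W$.

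Since $pA\cong R/g_0$ up to a shift, these are the dimensions of the images of $U$ and $R_1U$ in $R/g_0$. Let $\epsilon$ be the number of $u\in\PP(U)$ divisible by $g_0$; it is $0$ or $1$ when $\deg g_0\geq2$. For $\deg g_0=0,1,2,3$ the two dimensions are, respectively,
\[
(0,0),\qquad(1,1),\qquad(2-\epsilon,2),\qquad(2-\epsilon,3-\epsilon).
\]
Hence $n_g(\Lambda)=\alpha+\alpha'\epsilon$, where $\alpha$ and $\alpha'$ depend only on $p$ and $g$. By Observation \ref{indep}, the contribution of such a $g$ to \eqref{steptwo} does not depend on $f$.

Finally, each $g$ coprime to $p$ contributes $\gamma$ times the number of nondegenerate $\Lambda$ with $\Lambda(g)=0$, minus $\gamma\,\nu(g,f)$.
\end{proof}

\section{Involutions of the projective line}

In general $\nu(g,f)$ counts the complement of a plane cubic. When $g$ is a square the cubic is singular, and we can compute the number exactly.

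\begin{definition}
Over $\FF_{q^2}$ the quartic $f$ is a product of two conjugate quadrics. They span a pencil $\sigma_f\subset R_2$ that is defined over $k$ and has no base point.
\end{definition}

\begin{observation}\label{pencils}
(1) The pencil $\sigma_f$ is the only pencil $\sigma$ over $k$ with $f\in\mathrm{Sym}^2\sigma$. Indeed, over $\bar k$ such pencils correspond to the three ways of pairing the roots of $f$, and a $4$-cycle preserves exactly one pairing.

(2) Each of the $q^2$ pencils without base point equals $\sigma_f$ for exactly $(q^2-1)/4$ quartics $f$. Indeed, the pencil defines a double cover of $\PP^1$, and both branch points are defined over $\FF_{q^2}$. So $(q^2-1)/2$ points of $\PP^1(\FF_{q^2})$ have a fibre that is irreducible over $\FF_{q^2}$. None of them is defined over $k$, and the quartics $f$ correspond to their conjugate pairs.
\end{observation}

\begin{lemma}\label{square}
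Let $w$ be an irreducible quadric or the square of a linear form. Then
\[
\nu(w^2,f)=q^2\pm1-q\,[w\in\sigma_f].
\]
\end{lemma}

\begin{proof}
We count the degenerate points of the plane $\Lambda(w^2)=\Lambda(f)=0$. We must show that their number, minus $q\,[w\in\sigma_f]$, is $q$ or $q+2$. In coordinates $X,Y$ write $f=\sum f_iX^{4-i}Y^i$ and $\Lambda_i=\Lambda(X^{4-i}Y^i)$. The degenerate points are the zeros of $\Delta=\det(\Lambda_{i+j})_{0\le i,j\le2}$.

\smallskip\emph{Case $w=X^2$.} Since $q$ is odd, we may arrange that $f_4=1$ and $f_3=0$. The plane is given by $\Lambda_0=0$ and $\Lambda_4=-f_1\Lambda_1-f_2\Lambda_2$. On it
\[
\Delta=\Lambda_1^2(f_1\Lambda_1+f_2\Lambda_2)+2\Lambda_1\Lambda_2\Lambda_3-\Lambda_2^3 .
\]
There is one zero with $\Lambda_1=0$. For $\Lambda_1=1$ there are $q-1$ zeros with $\Lambda_2\ne0$, and $q\,[f_1=0]$ zeros with $\Lambda_2=0$. The pencils through $X^2$ without base point are $\langle X^2,(Y+cX)^2\rangle$. As $f_3=0$, we have $w\in\sigma_f$ if and only if $f_1=0$.

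\smallskip\emph{Case $w$ irreducible.} Write $w=XY$ with $X,Y$ conjugate over $\FF_{q^2}$. Then $\Lambda_{4-i}=\bar\Lambda_i$, $f_{4-i}=\bar f_i$ and $f_0\neq0$. With $\tr$ the trace to $k$, the plane is given by $\Lambda_2=0$ and $\tr(f_0\Lambda_0+f_1\Lambda_1)=0$. On it $\Delta=-\tr(\Lambda_0\bar\Lambda_1^2)$.

There is one zero with $\Lambda_1=0$. Now fix $\Lambda_1$ in one of the $q+1$ classes of $\FF_{q^2}^*/k^*$. Then $\Lambda_0$ runs over an affine $k$-line, on which $\Delta$ is an affine function. It has exactly one zero unless $\bar\Lambda_1^2\in kf_0$, which happens for $0$ or $2$ classes. For such a class $\Delta$ is constant, and it vanishes if and only if $\tr(f_1\Lambda_1)=0$.

Put $\alpha=\theta\bar\Lambda_1$, where $\bar\theta=-\theta\neq0$. The last two conditions say that $f_0\in k\alpha^2$ and $f_1\in k\alpha$, that is,
\[
f\in\mathrm{Sym}^2\langle XY,\ \alpha X^2+\bar\alpha Y^2\rangle .
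\]
The classes of $\alpha$ correspond bijectively to the pencils through $w$. By Observation \ref{pencils}(1), the number of lines on which $\Delta$ vanishes identically is $[w\in\sigma_f]$.
\end{proof}

For a point $P$ of degree two, let $\iota_P\in\PGL_2(k)$ be the involution whose fixed points are the two roots of $P$.

\begin{proposition}\label{invol}
The function $[\iota_P\lambda=\lambda']$ is admissible. Here $P$ has degree two and $\lambda,\lambda'$ are rational points.
\end{proposition}

\begin{proof}
Let $w_0$ be a point of degree one or two, and let $w$ be the quadric $w_0^2$ or $w_0$ accordingly. For a squarefree form $p$ we write $\mu(p)=\mu(\cO/p)$, which is the usual M\"obius function. Let $p'$ run over the squarefree forms coprime to $w_0$ with $\deg(w_0p')\le4$. For every quartic $g$ we have
\[
\sum_{p'}\mu(p')\sum_{p_1\mid w_0p'}\mu(p_1)\,[\gcd(g,p_1)=1]=\sum_{p'}\mu(p')\,[\,w_0p'\mid g\,]=[\,g=w^2\,].
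\]
Define $\Xi(w_0,f)$ as the average, over all irreducible quintics $p_0$, of
\[
\sum_{p'}\sum_{p_1\mid w_0p'}\mu(p')\,\mu(p_1)\,B(p_0p_1,f).
\]
The factor $p_0$ only serves to make the degree large enough. Sums over squarefree forms are sums over tuples of distinct points, so $\Xi$ is admissible. By Lemma \ref{gadget} it equals $-\gamma\,\nu(w^2,f)$ plus a term independent of $f$. By Lemma \ref{square},
\[
\gamma^{-1}\big(\Xi(w_0,f)-\Xi(w_0,f')\big)\in q\big([w\in\sigma_f]-[w\in\sigma_{f'}]\big)+\{-2,0,2\}.
\]
The nine possible values are distinct scalars. Polynomials in an admissible function are admissible, so Lagrange interpolation shows that $[w\in\sigma_f]\,[w\notin\sigma_{f'}]$ is admissible.

We sum over $f'$. The quadric $w$ lies in $q$ pencils without base point if $\deg w_0=1$, and in $q+1$ if $\deg w_0=2$. By Observation \ref{pencils}(2), the sum is a nonzero scalar multiple of $[w\in\sigma_f]$. So this indicator is admissible.

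Finally, $\iota_P\lambda=\lambda'$ holds if and only if $\lambda\ne\lambda'$ and $P$ lies in the pencil $\langle\lambda^2,\lambda'^2\rangle$. Therefore
\[
[\iota_P\lambda=\lambda']=[\lambda\neq\lambda']\ \frac4{q^2-1}\sum_f[P\in\sigma_f]\,[\lambda^2\in\sigma_f]\,[\lambda'^2\in\sigma_f].\qedhere
\]
\end{proof}

\begin{lemma}\label{group}
For every $t$, the function $\sum_{g\in\PSL_2(k)}\prod_{i=1}^t[g\lambda_i=\lambda'_i]$ of $2t$ rational points is admissible.
\end{lemma}

\begin{proof}
Consider the elements $\sum a_gg$ of the group algebra of $\PGL_2(k)$ for which $\sum_ga_g\prod_i[g\lambda_i=\lambda_i']$ is admissible. They are closed under linear combinations. They are also closed under products, by summation over the intermediate points. By Proposition \ref{invol} they include $Z=\sum_P\iota_P$.

The element $Z$ is the sum of the conjugacy class of the $q(q-1)/2$ involutions that lie in nonsplit tori. The irreducible characters of $\PGL_2(k)$ have degrees $1$, $q$, $q+1$ and $q-1$. Their values on this class are $\pm1$, $\pm1$, $0$ and $\pm2$, respectively \cite[\S5.2]{FH}. So $Z$ acts in these representations by $\pm q(q-1)/2$, $\pm(q-1)/2$, $0$ and $\pm q$. Hence
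\[
Z^2\,(Z^2-q^2)\,\big(4Z^2-(q-1)^2\big)
\]
acts by the same nonzero scalar in the two representations of degree one, and by zero in all the others. It is therefore a nonzero scalar multiple of $\sum_{g\in\PSL_2(k)}g$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{C}]
Take three distinct rational points as variables and call them $\infty,0,1$. They identify $\PP^1(k)\setminus\{\infty\}$ with $k$. We show that the graphs of the field operations are admissible functions of their arguments and of these three points.

An element of $\PSL_2(k)$ with $g\infty=\infty$ and $g0=b\ne0$ has no finite fixed point if it is the translation by $b$, and exactly one otherwise. So for $b\neq0$,
\[
[a+b=c]=\sum_{g\in\PSL_2(k)}[g\infty=\infty]\,[g0=b]\,[ga=c]\,\Big(1-\sum_{t\ne\infty}[gt=t]\Big).
\]
For $b=0$ the relation is an equality of points. By Lemma \ref{group}, addition is admissible.

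The map $t\mapsto-1/t$ lies in $\PSL_2(k)$, and it is the only element that sends $0,\infty,1$ to $\infty,0,-1$. So inversion is admissible. Squaring is then admissible by Hua's identity
\[
a^2=\big(a^{-1}-(a+1)^{-1}\big)^{-1}-a\qquad(a\ne0,-1),
\]
the two exceptions being treated by equalities. Multiplication follows from $2ab=(a+b)^2-a^2-b^2$. In all these constructions the auxiliary points are uniquely determined, so summing over them gives exactly the indicator of the relation.

It follows that the indicator of any system of polynomial equations over $\ZZ$ is admissible. Let $Y$ be affine. Summing over all the variables gives $(q^3-q)\,\#Y(\FF_q)$, which is accessible by Proposition \ref{couple}. A general $Y$ is a finite disjoint union of locally closed affine subschemes.
\end{proof}

\begin{lemma}\label{grow}
For every weighted stratum $G$ there is an $N$ with the following property. If $\nn$ has entries $n\ge N$ and $m\geq n+N$, then $\Hi^{\nn}(0)^{\TT}$ has an open and closed subscheme $Z$, defined over $\ZZ$, with $\#Z(\FF_q)=\pi(q)\,\#G(\FF_q)$ for a nonzero polynomial $\pi$.
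\end{lemma}

\begin{proof}
For $b\ge a\gg0$ we replace the pair $J\supset I$ by
\[
\xi J+(\eta^a)\ \supset\ \xi I+(\eta^b).
\]
This adds $a$ and $b$ to the colengths. The new Hilbert functions are $h_1(d-3)+[d\text{ even},\ 0\le d<2a]$ and its analogue for $h_2$ and $b$.

We claim that every homogeneous ideal $J'$ with the first Hilbert function has this form. It contains all monomials of the odd degree $2a-5$. So in degree $2a-2$ it contains the multiples of $\xi$, and by dimension nothing else. Multiplying by powers of $\eta$, we see that all its elements of degree less than $2a$ are multiples of $\xi$. Hence $J'=\xi J+(\eta^a)$ with $J=(J':\xi)$. The same holds for the second ideal. Thus, for all $n$ and $m-n$ large, there is a weighted stratum with colengths $n,m$ and with the same number of points as $G$.

It remains to insert the other entries of $\nn$. Let $K\supset K'$ be consecutive terms of $R'\supset J\supset I\supset0$. We realize the intermediate colengths by ideals that agree with $K'$ below some degree $d$ and with $K$ above $d$. This is a condition on Hilbert functions, and in degree $d$ any subspace between $K'_d$ and $K_d$ gives an ideal. The choices form a product of flag varieties, whose dimensions do not depend on $J$ and $I$.
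\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose a model of $Y$ over $\ZZ$. By Theorem \ref{C} there are integer polynomials $c\neq0$ and $c_i$ such that
\begin{equation}\label{final}
c(q)\,\#Y(\FF_q)=\sum_ic_i(q)\,\#G_i(\FF_q)
\end{equation}
for all finite fields of large characteristic. Let $\chi(X)=\sum(-1)^jH^j(X_{\overline\QQ},\QQ_\ell)$ in the Grothendieck group of Galois representations, and let $\LL=\QQ_\ell(-1)$. The trace formula and the Chebotarev density theorem turn \eqref{final} into
\[
c(\LL)\,\chi(Y)=\sum_ic_i(\LL)\,\chi(G_i).
\]
The Tate twists of $V$ are pairwise non-isomorphic. So the part of $\chi(X)$ made of these twists can be written uniquely as $\chi_V(X)\cdot V$, with $\chi_V(X)\in\ZZ[\LL^{\pm1}]$.

By purity \cite{De}, the representation $V$ occurs in only one cohomological degree of $Y$. Hence $\chi_V(Y)\ne0$, and so $\chi_V(G_i)\ne0$ for some $i$. Apply Lemma \ref{grow} to this stratum. The same argument gives $\chi_V(Z)=\pi(\LL)\chi_V(G_i)\ne0$, so a twist of $V$ is a constituent of $H^*(Z)$. We conclude by Lemma \ref{loc}(1).
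\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By a theorem of Katz \cite[Theorem 6.1.2]{Ka}, an integral linear relation among point counts that holds over all finite fields of large characteristic also holds among the Hodge--Deligne polynomials $E(X;u,v)$. So \eqref{final} and Lemma \ref{grow} hold for these polynomials, with $q$ replaced by $uv$.

Take for $Y$ the $j$-th power of an elliptic curve. Then $E(Y)$ has a monomial $u^av^b$ with $a-b=j$, and multiplication by a nonzero polynomial in $uv$ preserves this property. So some $E(G_i)$ has such a monomial, and so does the corresponding $E(Z)$. Lemma \ref{loc}(1) gives the Hodge number of $\Hi^{\nn}(0)$.

A generic one-parameter subgroup of the torus of the plane has finitely many fixed points on $\Hi^{\nn}(0)$, the flags of monomial ideals. So Lemma \ref{loc}(2) shows that the odd homology is not zero. Finally, a projective variety stratified by products of affine spaces and tori has only Hodge types $(a,a)$, by the long exact sequences of cohomology with compact supports.
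\end{proof}

\begin{thebibliography}{GGGL}
\bibitem[BB]{BB} P. Belkale, P. Brosnan, Matroids, motives, and a conjecture of Kontsevich, \emph{Duke Math. J.} 116 (2003).
\bibitem[Bo]{Bo} D. Boccalini, \emph{Homology of the three flag Hilbert scheme}, thesis no.~7244, EPFL, 2016.
\bibitem[BE]{BE} M. Bulois, L. Evain, Nested punctual Hilbert schemes and commuting varieties of parabolic subalgebras, \emph{J. Lie Theory} 26 (2016).
\bibitem[Bu]{Bu} A. Buryak, The classes of the quasihomogeneous Hilbert schemes of points on the plane, arXiv:1011.4459.
\bibitem[Ch]{Ch} J. Cheah, Cellular decompositions for nested Hilbert schemes of points, \emph{Pacific J. Math.} 183 (1998).
\bibitem[De]{De} P. Deligne, La conjecture de Weil I, \emph{Publ. Math. IH\'ES} 43 (1974).
\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem[ES]{ES} G. Ellingsrud, S. A. Str\o mme, On the homology of the Hilbert scheme of points in the plane, \emph{Invent. Math.} 87 (1987).
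\bibitem[FGLR]{FGLR} N. Fasola, M. Graffeo, D. Lewa\'nski, A. T. Ricolfi, Invariants of nested Hilbert and Quot schemes on surfaces, arXiv:2503.14175.
\bibitem[FH]{FH} W. Fulton, J. Harris, \emph{Representation theory: a first course}, Springer, 1991.
\bibitem[GGGL]{GGGL} F. Giovenzana, L. Giovenzana, M. Graffeo, P. Lella, New components of Hilbert schemes of points and 2-step ideals, arXiv:2507.02789.
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, Equivariant cohomology, Koszul duality, and the localization theorem, \emph{Invent. Math.} 131 (1998).
\bibitem[G\"o]{Go} L. G\"ottsche, The Betti numbers of the Hilbert scheme of points on a smooth projective surface, \emph{Math. Ann.} 286 (1990).
\bibitem[Je]{Je} J. Jelisiejew, Pathologies on the Hilbert scheme of points, \emph{Invent. Math.} 220 (2020).
\bibitem[Kap]{Kap} M. Kapranov, Eisenstein series and quantum affine algebras, \emph{J. Math. Sci.} 84 (1997).
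\bibitem[Kat]{Ka} N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, Mixed Hodge polynomials of character varieties, \emph{Invent. Math.} 174 (2008).
\bibitem[MS]{MS} D. Maclagan, G. G. Smith, Smooth and irreducible multigraded Hilbert schemes, arXiv:0811.3594.
\bibitem[Mn]{Mn} N. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, \emph{Lecture Notes in Math.} 1346, Springer, 1988.
\bibitem[RS]{RS} R. Ramkumar, A. Sammartano, Rational singularities of nested Hilbert schemes, arXiv:2109.09002.
\bibitem[RT]{RT} T. Ryan, G. Taylor, Irreducibility and singularities of some nested Hilbert schemes, arXiv:2106.06570.
\bibitem[Va]{Va} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, \emph{Invent. Math.} 164 (2006).
\end{thebibliography}
\end{document}
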